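# The fractional Calderón problem with unknown order, metric, domain and perturbation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Covi, Mönkkönen, Railo and Uhlmann proved that partial exterior data for $(-\Delta)^s+P$ in a known bounded domain determine a differential operator $P$ of order $m<2s$. We show that the same data for $(-\Delta_g)^s+P$ simultaneously determine $s$, the manifold and its metric, the domain and $P$. This holds on every complete Riemannian manifold, for every noninteger $s>0$, and with disjoint input and observation sets. The perturbation may be rough, nonsymmetric and of any order, provided the interior problem is Fredholm. When the principal part is known and the coefficients are in the bounded class of that paper, we also show that $\binom{n+m}{m}$ random measurements determine $P$, and that this number is optimal.

## 1. Introduction

### 1.1. Known results

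Let $\Omega\subset\mathbb R^n$ be bounded and open, and let $W,W'\subset\Omega_e=\mathbb R^n\setminus\overline\Omega$ be nonempty open sets. Let $s>0$ be a noninteger and $P=\sum_{|\alpha|\le m}a_\alpha\partial^\alpha$ with $m<2s$. Assume that zero is not a Dirichlet eigenvalue of $(-\Delta)^s+P$. Extending [GSU, RS, CLR], the paper [CMRU, Theorems 1.1 and 1.4] proves that the Dirichlet-to-Neumann map from $W$ to $W'$ determines $P|_\Omega$ in two classes:

- **(P1)** $a_\alpha\in M_0(H^{s-|\alpha|}\to H^{-s})$, the closure of $C_c^\infty(\mathbb R^n)$ in the multiplier norm.
- **(P2)** $\Omega$ is Lipschitz and $a_\alpha\in H^{r_\alpha,\infty}(\Omega)$, where $r_\alpha=\max(0,|\alpha|-s)$, slightly increased if it lies in $\frac12+\mathbb Z$.

There are several other results in which the operator under the fractional power is known. They cover variable coefficients [GLX], obstacles [CLL], and coercive local perturbations of higher order on possibly unbounded domains [RZ]. Lin and Liu [LL] recover the exponents and coefficients in a sum of powers of a known operator.

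An unknown metric has been recovered for $0<s<1$ and $P=0$ on closed manifolds [FGKU], on complete manifolds [CO], and from exterior data in $\mathbb R^n$ [FGKRSU]. On closed manifolds satisfying geometric hypotheses, a potential was added in [FKU1], and a drift by Cai and Chen (see [FKU2, §1.1]).

The best simultaneous result known to me is due to Feizmohammadi, Krupchyk and Uhlmann [FKU2]. For $0<s<1$, Cauchy data on one open set determine a closed manifold, its metric and a smooth potential known on that set. Their proof uses the symmetry of $(-\Delta_g)^s+V$ and the coincidence of the input and observation sets. They announce a Euclidean version for potentials, which I have not seen.

### 1.2. New results

Throughout, $(M,g)$ is a smooth, connected, complete Riemannian manifold without boundary, of dimension $n\ge1$. It may be compact. We put $A=-\Delta_g$ and $\langle u,v\rangle=\int uv\,dV_g$, and write $\|\cdot\|$ for the $L^2$ norm. Functions are complex valued, and $L^2(\Omega)\subset L^2(M)$ by zero extension. For $\Omega\subset M$ open, $\widetilde H^r(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in the norm $\|u\|_{H^r}=\|(1+A)^{r/2}u\|$, and $H^{-r}(\Omega)$ is its dual.

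Let $s>0$ be a noninteger. Let $P$ be a linear differential operator in $\Omega$, of any order, with distributional coefficients. We call $(M,g,s,\Omega,P)$ **admissible** if, for some $r\ge s$, the operator $A^s+P$ extends to a Fredholm operator $\widetilde H^r(\Omega)\to H^{-r}(\Omega)$. Fix such an $r$. For open sets $W,W'$ not meeting $\Omega$, the exterior data are
$$
\mathcal C=\big\{(f,\,A^su|_{W'}):\ f\in C_c^\infty(W),\ u-f\in\widetilde H^r(\Omega),\ (A^s+P)u=0\text{ in }\Omega\big\}.
$$
If the Dirichlet problem is uniquely solvable, this is the graph of the partial Dirichlet-to-Neumann map.

We compare two configurations under the following hypothesis.

**(G)** $M_1$ and $M_2$ have a common connected open subset $O$ on which $g_1=g_2$. The nonempty open sets $W,W'\subset O$ meet neither $\Omega_1$ nor $\Omega_2$.

The sets $W,W'$ may be disjoint, and $O$ may meet $\Omega_j$.

**Theorem A.** *Let $(M_j,g_j,s_j,\Omega_j,P_j)$, $j=1,2$, be admissible and satisfy (G). If $\mathcal C_1=\mathcal C_2$, then $s_1=s_2$, and there is a smooth isometry $\Phi:M_1\to M_2$ with $\Phi|_O=\mathrm{id}$ such that*
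$$
\Phi(\Omega_1)=\Omega_2\ \text{ up to a null set},\qquad P_1=\Phi^*P_2\ \text{ in }\Omega_1\cap\Phi^{-1}(\Omega_2).
$$
*If $W=W'=O$, the assumption $g_1=g_2$ on $O$ can be omitted.*

If each $\Omega_j$ is the interior of its closure, it follows that $\Phi(\Omega_1)=\Omega_2$.

Section 6 shows that (P1) and (P2) are admissible for every complete metric on $\mathbb R^n$. It also gives admissible classes with $m=2s$ and $m>2s$. Three special cases show what is gained.

1. Take $M_j=O=\mathbb R^n$ with the Euclidean metric. We obtain both main theorems of [CMRU], without the eigenvalue condition and without knowing $s$ or $\Omega$. (After shrinking $W,W'$ to be disjoint, the map of [CMRU] is $f\mapsto(-\Delta)^su|_{W'}$, by locality of $P$.)
2. Take $M_j=\mathbb R^n$ and $O=\Omega_e$ connected. The data determine $s$, $g$ and $P$ together, up to a diffeomorphism fixing $\Omega_e$. The main theorem of [FGKRSU] is contained in the case $P=0$, $s_1=s_2<1$.
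3. Take $W=W'=O$. We obtain, for exterior Dirichlet data, the simultaneous recovery of [FKU2] without compactness, symmetry, smoothness of $P$, or a restriction on its order.

Theorem A follows from a result in which the interior operator need not be differential. Let
$$
\psi(\lambda)=\sum_i b_i\lambda^{\gamma_i}
$$
be a nonempty finite sum with $b_i\in\mathbb C\setminus\{0\}$ and distinct nonintegers $\gamma_i>0$. Put $\Psi=\psi(A)$. For $u\in L^2(M)$, define the distribution $\Psi u$ by $\langle\Psi u,h\rangle=\langle u,\Psi h\rangle$.

Let $\Omega\subset M$ be open, possibly empty. Let $L$ be **any Fredholm operator in $L^2(\Omega)$**, meaning a closed, densely defined operator with finite-dimensional kernel and closed range of finite codimension. Set
$$
\mathcal C=\big\{(f,\,\Psi(f+v)|_{W'}):\ f\in C_c^\infty(W),\ v\in D(L),\ Lv=-\Psi f|_\Omega\big\}.
$$

**Theorem B.** *Let $(M_j,g_j,\psi_j,\Omega_j,L_j)$, $j=1,2$, satisfy (G). Then $\mathcal C_1=\mathcal C_2$ if and only if $\psi_1=\psi_2$ and there is a smooth isometry $\Phi:M_1\to M_2$ such that $\Phi|_O=\mathrm{id}$, $\Phi(\Omega_1)=\Omega_2$ up to a null set, and $L_1\Phi^*=\Phi^*L_2$ with equality of domains.*

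*If $W=W'=O$ and $\psi_j(\lambda)=\lambda^{s_j}$, the assumption $g_1=g_2$ on $O$ can be omitted.*

Thus boundary conditions and nonlocal interactions inside $\Omega$ are also determined. The connectedness of $O$ cannot be dropped (Remark 8).

Our last result concerns the number of measurements. Fix the Euclidean metric, a bounded Lipschitz domain $\Omega$, nonempty open sets $W,W'\subset\Omega_e$, and $m<2s$. Let $\mathcal P$ be the set of operators of class (P2) for which zero is not a Dirichlet eigenvalue. Write $\Lambda_Pf=(-\Delta)^su|_{W'}$ and $N=\binom{n+m}{m}$.

**Theorem C.** *There is a probability measure $\mu$ on $C_c^\infty(W)$, depending only on $W$, with the following property. For every $P_1\in\mathcal P$ and $\mu^{\otimes N}$-almost every $(f_1,\dots,f_N)$, the only $P_2\in\mathcal P$ satisfying $\Lambda_{P_2}f_i=\Lambda_{P_1}f_i$ for all $i$ is $P_1$. If $P_1$ has smooth coefficients, no $N-1$ inputs determine it in this sense.*

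Generic recovery from $n+1$ measurements was proved in [CLR] for $m=1$ and smooth compactly supported coefficients. For $m=0$, see [GRSU].

### 1.3. Method

The data are the sum of a free term $\langle\Psi f,h\rangle$ and an interior response. Replace $f,h$ by $A^kf,A^lh$, with $k$ and $l$ independent. The free term then gives the moments of a measure on the *diagonal* of a quadrant. The response gives the moments of an *absolutely continuous* measure. The moment problem is determinate, so the two terms can be separated, whatever the interior operator is. This is the main new step.

The one-variable moment argument goes back to [FGKU], and its resolvent form (Lemmas 2 and 3 below) appears on $\mathbb R^n$ in [LL]. The local resolvent is also the intermediate object in [FKU2]. Runge approximation by duality is from [GSU].

## 2. Tools

Put $S(t)=\cos(t\sqrt A)$ and, for $\tau>0$,
$$
R(\tau)=(A+\tau^2)^{-1}=\frac1\tau\int_0^\infty e^{-\tau t}S(t)\,dt. \tag{1}
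$$
We use two standard facts about the wave equation on complete manifolds; see [T, KKL, HLOS].

- *Finite speed of propagation.* $S(t)f$ is supported within distance $|t|$ of $\operatorname{supp}f$.
- *Tataru's theorem.* Let $E$ be open and nonempty. A smooth solution of the wave equation that vanishes on $(-T,T)\times E$ vanishes wherever $|t|+d(x,E)<T$.

With $E^T=\{x:d(x,E)<T\}$, these give
$$
\overline{\operatorname{span}}\{S(t)f:\ |t|<T,\ f\in L^2(E)\}=L^2(E^T). \tag{2}
$$
The inclusion $\subset$ is finite speed. If $u$ is orthogonal to the left side, then $S(t)u=0$ on $(-T,T)\times E$. Tataru's theorem, applied after mollifying in $t$, gives $u=0$ on $E^T$.

We also use two elementary facts. A Fredholm operator has a bounded right inverse on its range. Secondly:

**(D)** A dense subspace of a Banach space meets every closed subspace $Z$ of finite codimension in a dense subspace of $Z$.

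**Lemma 1.** *Let $\nu$ be a complex measure on $(0,\infty)^p$ with $\int e^{c|x|}\,d|\nu|<\infty$ for some $c>0$. If $\int x^{2\alpha}\,d\nu=0$ for every multi-index $\alpha$, then $\nu=0$.*

*Proof.* Extend $\nu$ to $\mathbb R^p$ evenly in each variable. All moments of the extension vanish. Its Fourier transform is holomorphic near $\mathbb R^p$ and has zero Taylor series at the origin, so it is zero. ∎

Associate with $\psi$ the function
$$
\sigma(\tau)=-\frac2\pi\sum_i b_i\sin(\pi\gamma_i)\,\tau^{2\gamma_i+1},\qquad\tau>0.
$$
Since no $\gamma_i$ is an integer, $\sigma$ determines $\psi$ and has only isolated zeros.

**Lemma 2.** *Let $f\in C_c^\infty(M)$, and let $Y\subset M$ be measurable with $d(Y,\operatorname{supp}f)\ge\delta>0$. Then*
$$
\int_0^\infty e^{\delta\tau/2}\,\|\sigma(\tau)R(\tau)f\|_{L^2(Y)}\,d\tau\le C_{\psi,\delta}\|f\|, \tag{3}
$$
*and for every integer $k\ge0$,*
$$
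\Psi A^kf|_Y=\int_0^\infty(-\tau^2)^k\sigma(\tau)R(\tau)f|_Y\,d\tau\quad\text{in }L^2(Y). \tag{4}
$$

*Proof.* By (1) and finite speed, $\|R(\tau)f\|_{L^2(Y)}\le\tau^{-2}e^{-\delta\tau}\|f\|$. This gives (3), since each $\tau^{2\gamma_i-1}$ is integrable at zero.

For $0<a<1$ and $w\in D(A)$, the spectral theorem gives
$$
A^aw=\frac{2\sin\pi a}{\pi}\int_0^\infty\tau^{2a-1}R(\tau)Aw\,d\tau. \tag{5}
$$
Write $\gamma_i=a+l$ with $l\ge0$ an integer, and take $w=A^{l+k}f$. Since $R(\tau)A=1-\tau^2R(\tau)$ and all $A^pf$ vanish on $Y$,
$$
R(\tau)A^{l+k+1}f=(-\tau^2)^{l+k+1}R(\tau)f\quad\text{on }Y.
$$
Now use $\sin\pi\gamma_i=(-1)^l\sin\pi a$ and sum over $i$. ∎

Suppose that $Y'$ is open and $d(Y,Y')>0$. The case $k=0$ and duality give
$$
\|\Psi f\|_{L^2(Y)}\le C\|f\|\quad(f\in C_c^\infty(Y')),\qquad \|\Psi v\|_{L^2(Y')}\le C\|v\|\quad(v\in L^2(Y)). \tag{6}
$$
In particular, the observations in $\mathcal C$ are functions in $L^2_{\rm loc}(W')$.

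**Lemma 3.** *Let $V\subset M$ be open and nonempty.*

*(a) If $u\in L^2(M)$ and $u=\Psi u=0$ in $V$, then $u=0$.*

*(b) If $\Omega\cap V=\emptyset$, then $\{\Psi f|_\Omega:f\in C_c^\infty(V)\}$ is dense in $L^2(\Omega)$.*

*Proof.* For $h\in C_c^\infty(V)$, formula (4) with $Y=M\setminus V$ gives
$$
0=\langle u,\Psi A^kh\rangle=\int_0^\infty(-\tau^2)^k\sigma(\tau)\langle u,R(\tau)h\rangle\,d\tau .
$$
By (3) and Lemma 1, $\langle u,R(\tau)h\rangle=0$ for all $\tau$. Uniqueness of the Laplace transform in (1) gives $\langle u,S(t)h\rangle=0$ for all $t$. Hence $u=0$ by (2). For (b), apply (a) to any $u\in L^2(\Omega)$ annihilating the stated space. ∎

## 3. Separating the free term

In Sections 3–5 we assume the hypotheses of Theorem B and $\mathcal C_1=\mathcal C_2$. Choose coordinate balls $B\Subset W$ and $B'\Subset W'$ with disjoint closures. Define the Hilbert spaces
$$
\mathcal H=\bigoplus_{j=1}^2L^2(\Omega_j\cup B'),\qquad \mathcal H'=\bigoplus_{j=1}^2L^2(\Omega_j\cup B).
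$$
For $f\in C_c^\infty(B)$ and $h\in C_c^\infty(B')$, put
$$
Jf=\big(\Psi_jf|_{\Omega_j\cup B'}\big)_{j=1,2}\in\mathcal H,\qquad J'h=\big(\Psi_jh|_{\Omega_j\cup B}\big)_{j=1,2}\in\mathcal H'.
$$
In each $M_j$, the ball $B$ has positive distance from $\Omega_j\cup B'$, and $B'$ has positive distance from $\Omega_j\cup B$. So Lemma 2 applies to $J$ and $J'$.

The next lemma is immediate, with $e=0$, if both $L_j$ are invertible. Its proof does not use the equality of the metrics on $O$.

**Lemma 4.** *There are a finite-dimensional space $\mathcal E\subset C_c^\infty(B)$ and a constant $C$ with the following property. For each $f\in C_c^\infty(B)$ there exist $e\in\mathcal E$ and $v_j\in L^2(\Omega_j)$ such that*
$$
\Psi_1(f+e+v_1)=\Psi_2(f+e+v_2)\ \text{ in }W',\qquad \|e\|+\|v_1\|+\|v_2\|\le C\|Jf\|. \tag{7}
$$

*Proof.* Let $Qf$ be the class of $\Psi_1f|_{\Omega_1}$ in the finite-dimensional space $L^2(\Omega_1)/\operatorname{ran}L_1$. Choose $\mathcal E$ so that $Q$ maps it bijectively onto $Q(C_c^\infty(B))$. Given $f$, take $e\in\mathcal E$ with $Q(f+e)=0$, and put $\tilde f=f+e$. Then $\|e\|\le C\|Qf\|\le C\|Jf\|$. By (6), $\|J\tilde f\|\le C\|Jf\|$.

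Since $Q\tilde f=0$, we can solve $L_1v_1=-\Psi_1\tilde f|_{\Omega_1}$ with $\|v_1\|\le C\|Jf\|$. Equality of the data provides $v_2\in D(L_2)$ satisfying $L_2v_2=-\Psi_2\tilde f|_{\Omega_2}$ and the identity in (7).

It remains to bound $v_2$. Write $v_2=v_2'+z$ with $\|v_2'\|\le C\|Jf\|$ and $z\in\ker L_2$. On $B'$,
$$
\Psi_2z=\Psi_1(\tilde f+v_1)-\Psi_2(\tilde f+v_2').
$$
By (6) and the definition of $J$, $\|\Psi_2z\|_{L^2(B')}\le C\|Jf\|$. By Lemma 3(a), $z\mapsto\|\Psi_2z\|_{L^2(B')}$ is a norm on the finite-dimensional space $\ker L_2$. Therefore $\|z\|\le C\|Jf\|$. ∎

**Proposition 5.** *For all $f\in C_c^\infty(B)$, $h\in C_c^\infty(B')$ and $\tau>0$,*
$$
\sigma_1(\tau)\langle R_1(\tau)f,h\rangle=\sigma_2(\tau)\langle R_2(\tau)f,h\rangle. \tag{8}
$$

*Proof.* Let $\beta(f,h)=\langle\Psi_1f,h\rangle-\langle\Psi_2f,h\rangle$. Pairing (7) with $h$ gives
$$
\beta(f,h)=\langle e+v_2,\Psi_2h\rangle-\langle e+v_1,\Psi_1h\rangle .
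$$
Since $e+v_j\in L^2(\Omega_j\cup B)$, it follows that
$$
|\beta(f,h)|\le C\|Jf\|\,\|J'h\|.
$$
Thus $\beta$ induces a bounded bilinear form on $\operatorname{ran}J\times\operatorname{ran}J'$. Extend it to the closures and compose with the orthogonal projections onto them. We obtain a bounded bilinear form $\mathcal B$ on $\mathcal H\times\mathcal H'$ with
$$
\beta(f,h)=\mathcal B(Jf,J'h)\qquad\text{for all }f\in C_c^\infty(B),\ h\in C_c^\infty(B'). \tag{9}
$$

Fix $f$ and $h$. Let $\rho(\tau)$ be the left side of (8) minus the right side, and put
$$
F(\tau)=\big(\sigma_j(\tau)R_j(\tau)f|_{\Omega_j\cup B'}\big)_j,\qquad H(\eta)=\big(\sigma_j(\eta)R_j(\eta)h|_{\Omega_j\cup B}\big)_j .
$$
The differential operators $A_1$ and $A_2$ agree on $O$; write $A$ for both. We apply (9) to $A^kf\in C_c^\infty(B)$ and $A^lh\in C_c^\infty(B')$. Since $A_j$ is symmetric and commutes with $\Psi_j$, the left side equals $\beta(A^{k+l}f,h)$. Using (4) on both sides, we obtain, for all $k,l\ge0$,
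$$
\int_0^\infty\tau^{2k+2l}\rho(\tau)\,d\tau=\int_0^\infty\!\!\int_0^\infty\tau^{2k}\eta^{2l}\,\mathcal B(F(\tau),H(\eta))\,d\tau\,d\eta. \tag{10}
$$

Let $\nu_1$ be the image of $\rho(\tau)\,d\tau$ under $\tau\mapsto(\tau,\tau)$. Let $\nu_2=\mathcal B(F(\tau),H(\eta))\,d\tau\,d\eta$. By (3), both are complex measures on $(0,\infty)^2$ with a finite exponential moment. By (10) and Lemma 1, $\nu_1=\nu_2$.

But $\nu_1$ is carried by the diagonal, and $\nu_2$ is absolutely continuous. So both vanish. Since $\rho$ is continuous, $\rho\equiv0$. ∎

## 4. The function $\psi$ and the manifold

**Lemma 6.** *We have $\psi_1=\psi_2$. Moreover, $R_1(\tau)f=R_2(\tau)f$ in $O$ for all $f\in L^2(O)$ and $\tau>0$.*

*Proof.* Let $G_j(x,y)$ be the kernel of $R_j(\tau)$. It is symmetric and smooth off the diagonal. For fixed $y$ it is locally integrable and satisfies $(A_j+\tau^2)G_j(\cdot,y)=\delta_y$. By Proposition 5, the function $K=\sigma_1G_1-\sigma_2G_2$ vanishes on $B'\times B$.

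Suppose $n\ge2$. The complement of the diagonal in $O\times O$ is connected, and there $K$ solves the elliptic equation $(A_x+A_y+2\tau^2)K=0$. By unique continuation for second order elliptic equations, $K=0$ off the diagonal.

By local integrability, $K(\cdot,y)=0$ as a distribution in $O$. Applying $A+\tau^2$ gives $(\sigma_1(\tau)-\sigma_2(\tau))\delta_y=0$. Hence $\sigma_1=\sigma_2$ and $\psi_1=\psi_2$. It follows that $G_1=G_2$ on $O\times O$ whenever $\sigma_1(\tau)\neq0$. The remaining values of $\tau$ follow by continuity.

Suppose $n=1$. Then $M_j$ is a circle of length $\ell_j$, or a line, in which case we put $\ell_j=\infty$. If $x,y$ are the ends of an embedded arc of length $z$ in $O$, then
$$
G_j(x,y)=\frac{e^{-\tau z}+e^{-\tau\ell_j}e^{\tau z}}{2\tau(1-e^{-\tau\ell_j})}.
$$
We know that $K=0$ for an interval of values of $z$. Comparing the coefficients of $e^{\pm\tau z}$ gives $\ell_1=\ell_2$ and $\sigma_1=\sigma_2$. The formula then gives $G_1=G_2$ on $O\times O$. ∎

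The next step is the boundary control method of Belishev and Kurylev [BK]; see [HLOS] for complete manifolds. We include a short proof, using an algebra of distance functions as in [BD].

**Lemma 7.** *There is a smooth isometry $\Phi:M_1\to M_2$ with $\Phi|_O=\mathrm{id}$.*

*Proof.* By Lemma 6 and (1), $S_1(t)f=S_2(t)f$ in $O$ for $f\in L^2(O)$. Since $2S(t)S(t')=S(t+t')+S(t-t')$, the rule
$$
U\sum_iS_1(t_i)f_i=\sum_iS_2(t_i)f_i,\qquad f_i\in L^2(O),
$$
is well defined and preserves norms. By (2) it extends to a unitary map $U:L^2(M_1)\to L^2(M_2)$. It is the identity on $L^2(O)$, and $US_1(t)=S_2(t)U$. Again by (2), for open sets $E_j\subset M_j$ and $T>0$,
$$
UL^2(E_1)=L^2(E_2)\quad\Longrightarrow\quad UL^2(E_1^T)=L^2(E_2^T). \tag{11}
$$

Let $z\in O$. Small metric balls about $z$ are the same in both manifolds. By (11), $U$ therefore intertwines multiplication by the indicator functions of $\{d_j(z,\cdot)<r\}$, for every $r>0$. Integrating against $e^{-r}dr$ shows that it intertwines multiplication by the functions $e^{-d_j(z,\cdot)}$.

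These functions are positive, and by completeness they lie in $C_0(M_j)$. They also separate points. Indeed, suppose $d_j(z,x)=d_j(z,x')$ for all $z\in O$. Take $z\in O\setminus\{x\}$, a minimizing geodesic from $z$ to $x$, and an interior point $z'\in O$ of this geodesic. Then $d_j(z,x')=d_j(z,z')+d_j(z',x')$. So the segment from $z$ to $z'$, followed by a minimizing geodesic to $x'$, is minimizing and hence unbroken. It has the same initial direction and length as the geodesic to $x$. Thus $x=x'$.

By the Stone–Weierstrass theorem, $UC_0(M_1)U^{-1}=C_0(M_2)$ as algebras of multiplication operators. By Gelfand duality, there is a homeomorphism $\Phi:M_1\to M_2$ with $U^{-1}aU=a\circ\Phi$ for $a\in C_0(M_2)$. Consequently $UL^2(E)=L^2(\Phi(E))$ for every open $E$. Since $U$ is the identity on $L^2(O)$, we have $\Phi|_O=\mathrm{id}$.

By (11), the open sets $\Phi(E^T)$ and $\Phi(E)^T$ agree up to a null set, so they have the same closure. Shrinking $E$ to a point $x$ shows that $d_1(x,y)<T$ implies $d_2(\Phi x,\Phi y)\le T$. The same argument applies to $\Phi^{-1}$. Hence $\Phi$ preserves distances, and it is a smooth isometry by the Myers–Steenrod theorem. ∎

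**Remark 8.** One cannot replace the connected set $O$ by $W\cup W'$. On $\mathbb R\times\mathbb S^1$, take the metrics $dx^2+w(x-a)^2d\theta^2$, $a=0,1$. Here $w>0$ is smooth, nonconstant, and equal to $1$ outside $[-1,1]$. Let $\Omega_j=\emptyset$, $W=\{x<-2\}$ and $W'=\{x>3\}$.

Between the two flat ends, the $k$-th Fourier mode of the resolvent kernel is a multiple of $e^{-\sqrt{\tau^2+k^2}\,(x-x')}$. This is translation invariant, so by (4) the data do not depend on $a$. An isometry fixing $W$ would fix each geodesic $\theta=\text{const}$ pointwise. It would then be the identity, although the metrics differ.

## 5. End of the proof of Theorem B

**The domain and the interior operator.** Identify the manifolds by $\Phi$, and write $\Psi=\Psi_1=\Psi_2$. Suppose $f\in C_c^\infty(W)$ and $L_1v_1=-\Psi f|_{\Omega_1}$. Equality of the data gives $v_2$ with $L_2v_2=-\Psi f|_{\Omega_2}$ and $\Psi(v_1-v_2)=0$ in $W'$. By Lemma 3(a), $v_1=v_2$. Thus
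$$
v\in D(L_1),\ L_1v=-\Psi f|_{\Omega_1}\quad\Longrightarrow\quad v\in D(L_2),\ L_2v=-\Psi f|_{\Omega_2}. \tag{12}
$$

Now let $v\in D(L_1)$ be arbitrary. Put $\Omega=\Omega_1\cup\Omega_2$, and let $F\in L^2(\Omega)$ be the zero extension of $L_1v$. The space
$$
Z=\{F'\in L^2(\Omega):F'|_{\Omega_1}\in\operatorname{ran}L_1\}
$$
is closed, has finite codimension and contains $F$. By Lemma 3(b) and (D), there are $f_k\in C_c^\infty(W)$ such that $F_k=-\Psi f_k|_\Omega$ lies in $Z$ and $F_k\to F$.

Let $X$ be a bounded right inverse of $L_1$ on its range, and set $v_k=v+X((F_k-F)|_{\Omega_1})$. Then $v_k\to v$ and $L_1v_k=F_k|_{\Omega_1}$. By (12), $v_k\in D(L_2)$ and $L_2v_k=F_k|_{\Omega_2}$. Since $L_2$ is closed,
$$
v\in D(L_2),\qquad L_2v=F|_{\Omega_2}.
$$
By symmetry, $D(L_1)=D(L_2)$. Taking closures gives $L^2(\Omega_1)=L^2(\Omega_2)$, so $\Omega_1$ and $\Omega_2$ agree up to a null set. The last display then says that $L_1=L_2$.

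The converse implication in Theorem B holds because isometries intertwine the Laplacians.

**The metric on the measurement set.** Suppose $W=W'=O$ and $\Psi_j=A_j^{s_j}$, without assuming that the metrics agree. It suffices to prove $g_1=g_2$ on each small coordinate ball $B\Subset O$.

Take $0\ne\chi\in C_c^\infty(B)$ and a nonzero real linear function $\varphi$ of the coordinates. Put $f_t=e^{it\varphi}\chi$ for $t\ge1$. By (6), $\|Jf_t\|$ is bounded. Lemma 4 and (6) then give
$$
\sup_{t\ge1}\|A_1^{s_1}f_t-A_2^{s_2}f_t\|_{L^2(B)}<\infty. \tag{13}
$$

On either manifold, put $A_t=t^{-2}A$ and $q=|d\varphi|_g^2$. We claim that
$$
\|A_t^sf_t-q^sf_t\|\to0\qquad(t\to\infty). \tag{14}
$$
For fixed $\tau>0$ we have $(A_t+\tau^2)\big((q+\tau^2)^{-1}f_t\big)=f_t+O(t^{-1})$ in $L^2$. Hence $(A_t+\tau^2)^{-1}f_t-(q+\tau^2)^{-1}f_t\to0$. Also $\|(A_t+\tau^2)^{-1}A_tf_t\|\le C\min(1,\tau^{-2})$. Dominated convergence in (5) proves (14) for $0<s<1$. The general case follows because, for integers $l\ge1$,
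$$
A_t^lf_t=e^{it\varphi}\Big(q^l\chi+\sum_{p=1}^{2l}t^{-p}\chi_p\Big),\qquad\chi_p\in C_c^\infty(B).
$$

Divide (13) by $t^{2\max(s_1,s_2)}$ and use (14). This gives $s_1=s_2$, and $|d\varphi|_{g_1}=|d\varphi|_{g_2}$ wherever $\chi\ne0$. Since $\varphi$ and $\chi$ are arbitrary, $g_1=g_2$ on $B$. ∎

## 6. Differential perturbations

**Proof of Theorem A.** Let $\mathcal L=A^s+P:\widetilde H^r(\Omega)\to H^{-r}(\Omega)$ be Fredholm. Let $L$ be its restriction to
$$
D(L)=\{v\in\widetilde H^r(\Omega):\mathcal Lv\in L^2(\Omega)\}.
$$
The Fredholm property gives $\|v\|_{H^r}\le C(\|\mathcal Lv\|_{H^{-r}}+\|v\|)$, so $L$ is closed in $L^2(\Omega)$. Its kernel is $\ker\mathcal L$. Its range is $L^2(\Omega)\cap\operatorname{ran}\mathcal L$, which is closed and of finite codimension in $L^2(\Omega)$.

Since $L^2(\Omega)$ is dense in $H^{-r}(\Omega)$, (D) shows that $\operatorname{ran}L$ is dense in $\operatorname{ran}\mathcal L$. By the open mapping theorem, $D(L)$ is dense in $\widetilde H^r(\Omega)$, and hence in $L^2(\Omega)$. Thus $L$ is a Fredholm operator in $L^2(\Omega)$.

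An input $f$ vanishes in $\Omega$. So the equation for $u=f+v$ is exactly $Lv=-A^sf|_\Omega$, and the two definitions of $\mathcal C$ agree. Theorem B gives $s_1=s_2$, the isometry and the assertion about the domains. After identifying the manifolds, it also gives $L_1=L_2$.

Assume $r_1\ge r_2$ without loss of generality, and let $\phi\in C_c^\infty(\Omega_1\cap\Omega_2)$. Choose $v_k\in D(L_1)=D(L_2)$ with $v_k\to\phi$ in $H^{r_1}$, and hence in $H^{r_2}$. In $\Omega_1\cap\Omega_2$ we have $\mathcal L_1v_k=\mathcal L_2v_k$. Passing to the limit and subtracting $A^s\phi$ gives $P_1\phi=P_2\phi$ there. ∎

**Examples.** Let $\Omega$ be relatively compact. By elliptic regularity and interpolation, $\widetilde H^r(\Omega)$ is the usual Sobolev space. It embeds compactly into $\widetilde H^{r'}(\Omega)$ for $0\le r'<r$.

*(i) The classes (P1) and (P2), for any complete metric on $\mathbb R^n$.* By Lax–Milgram, $A^s+1:\widetilde H^s(\Omega)\to H^{-s}(\Omega)$ is invertible. So $A^s+P$ is Fredholm of index zero once $P$ is compact between these spaces.

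In (P1), $P$ is a norm limit of operators of order $m<2s$ with smooth coefficients, and these are compact. In (P2), the proof of [CMRU, Lemma 4.1] gives $|\langle Pv,w\rangle|\le C\|v\|_{H^s}\|w\|_{H^{r'}}$ with $r'=\max r_\alpha<s$, which also implies compactness. The smooth density of $dV_g$ does not affect these bounds.

*(ii) Orders $m\ge2s$.* Suppose $r\ge s$, the operator $P:\widetilde H^r(\Omega)\to H^{-r}(\Omega)$ is bounded, and
$$
\operatorname{Re}\langle(A^s+P)v,\bar v\rangle\ge c\|v\|_{H^r}^2-C\|v\|^2\qquad(c>0).
$$
Then Lax–Milgram and compactness give admissibility. For coefficients smooth near $\overline\Omega$, this covers strongly elliptic $P$ of order $2r>2s$.

It also covers every such $P$ of odd order $m=2s$ with real leading coefficients, of any size, because $P+P^*$ then has order at most $2s-1$. An example is $(-\Delta_g)^{1/2}+b\cdot\nabla+q$ with $b$ real. The order $m=2s$ was excluded in [CMRU, Remark 2.7].

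*(iii) Nonelliptic operators of any order.* Let $P$ have smooth coefficients and satisfy $\operatorname{Re}\langle P\phi,\bar\phi\rangle\ge-C\|\phi\|^2$ on $C_c^\infty(\Omega)$. An example is a real drift, smooth near $\overline\Omega$, with $s<1/2$. Theorem B applies to every Fredholm extension $L$ of $(A^s+P)|_{C_c^\infty(\Omega)}$ in $L^2(\Omega)$, and determines both $P$ and the extension.

Such extensions exist, by an argument going back to Vishik. Let $L_0$ and $L_0'$ be the closures of $A^s+P$ and $A^s+P^*$ on $C_c^\infty(\Omega)$. Their graph norms control the $H^s$ norm, so both have finite-dimensional kernel and closed range. Hence $L_{\max}=(L_0')^*\supset L_0$ has closed range of finite codimension, with a bounded right inverse $X$ on that range. The restriction of $L_{\max}$ to
$$
D(L_0)+X(\operatorname{ran}L_{\max}\ominus\operatorname{ran}L_0)
$$
is closed, has kernel $\ker L_0$, and has range $\operatorname{ran}L_{\max}$.

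## 7. Proof of Theorem C

Let $P_1\in\mathcal P$, and let $L$ be its realization in $L^2(\Omega)$ from Section 6. By Example (i) and the eigenvalue condition, $L$ is invertible. The solution with input $f$ is $f+v_f$, where $v_f=-L^{-1}((-\Delta)^sf|_\Omega)$. Since the coefficients are bounded, $C_c^\infty(\Omega)\subset D(L)$.

**Interior regularity.** We claim that $D(L)\subset H^{2s}_{\rm loc}(\Omega)$. By the Kato–Ponce inequality [CMRU, Lemma 2.3], multiplication by a function in $H^{r_\alpha,\infty}(\mathbb R^n)$ is bounded on $H^{r_\alpha}$. By duality and interpolation, it is bounded on $H^t$ for $-r_\alpha\le t\le0$.

Suppose $v\in D(L)\cap H^t_{\rm loc}(\Omega)$ with $t\ge s$. Since $t-|\alpha|\ge-r_\alpha$, both $P_1v$ and $(-\Delta)^sv=Lv-P_1v$ lie in $H_{\rm loc}^{\min(0,t-m)}(\Omega)$. The operator $(-\Delta)^s$ is the sum of an elliptic pseudodifferential operator of order $2s$ and an operator mapping $L^2$ into $C^\infty$. Hence
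$$
v\in H_{\rm loc}^{\min(2s,\,t+2s-m)}(\Omega).
$$
As $m<2s$, iteration from $t=s$ proves the claim. By the closed graph theorem, the inclusion $D(L)\subset H^m_{\rm loc}(\Omega)$ is continuous for the graph norm.

**The measure.** Fix a ball $B\Subset W$. Choose $e_k\in C_c^\infty(B)$ with dense span in $L^2(B)$ and $\|e_k\|_{C^k}\le2^{-k}$. Let $\mu$ be the law of $f=\sum_k\xi_ke_k$, where the $\xi_k$ are independent and uniform on $[-1,1]$.

By (6), $\sum_k\|v_{e_k}\|_{D(L)}<\infty$ and $v_f=\sum_k\xi_kv_{e_k}$. By (6) and Lemma 3(b), the $v_{e_k}$ span a dense subspace of $D(L)$.

**Independence of the jets.** Put
$$
w_k(x)=(\partial^\alpha v_{e_k}(x))_{|\alpha|\le m}\in\mathbb C^N.
$$
Then $\sum_k|w_k(x)|<\infty$ for almost every $x\in\Omega$.

On a ball $K\Subset\Omega$, each monomial of degree at most $m$ agrees with an element of $C_c^\infty(\Omega)\subset D(L)$. It is therefore an $H^m(K)$ limit of finite linear combinations of the $v_{e_k}$. Along a subsequence, the $m$-jets converge almost everywhere. The jets of these monomials form a basis of $\mathbb C^N$ at every point, and subspaces of $\mathbb C^N$ are closed. Hence the vectors $w_k(x)$ span $\mathbb C^N$ for almost every $x\in\Omega$.

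Fix such an $x$. If $\ell$ is a nonzero linear functional on $\mathbb C^N$, then $\ell(w_k(x))\neq0$ for some $k$. Conditioning on all the variables except $\xi_k$ shows that $\ell(\sum_p\xi_pw_p(x))\ne0$ almost surely. So the random vector $\sum_p\xi_pw_p(x)$ lies in any fixed proper subspace with probability zero. Consequently, $N$ independent copies of it are almost surely linearly independent.

By Fubini's theorem, for $\mu^{\otimes N}$-almost every $(f_1,\dots,f_N)$,
$$
\det\big(\partial^\alpha v_{f_i}(x)\big)_{1\le i\le N,\ |\alpha|\le m}\ne0\quad\text{for almost every }x\in\Omega. \tag{15}
$$

**Uniqueness.** Fix a tuple satisfying (15). Suppose $P_2\in\mathcal P$ gives the same $N$ measurements. As in [GRSU], Lemma 3(a) shows that the solutions for $P_1$ and $P_2$ with input $f_i$ coincide. Subtracting the equations gives
$$
\sum_{|\alpha|\le m}(a_{1,\alpha}-a_{2,\alpha})\,\partial^\alpha v_{f_i}=0\quad\text{a.e. in }\Omega,\qquad i=1,\dots,N.
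$$
By (15), $P_1=P_2$.

**Optimality.** Let $P_1$ have smooth coefficients, and take any inputs $f_1,\dots,f_{N-1}$. By elliptic regularity, the $v_{f_i}$ are smooth in $\Omega$. The $(N-1)\times N$ matrix $(\partial^\alpha v_{f_i}(x))$ has constant rank on some ball. Its kernel is a nonzero smooth vector bundle there, so it has a nonzero compactly supported smooth section $(q_\alpha)$.

For small $\varepsilon\neq0$, the operator $P_2=P_1+\varepsilon\sum q_\alpha\partial^\alpha$ belongs to $\mathcal P$ and differs from $P_1$. It has the same solutions, and hence the same measurements, for these $N-1$ inputs. ∎
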